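\documentclass[12pt]{article}

\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{paralist}

\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tail}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{The Range of $k$-Simplicial\\ $(d-k)$-Simple Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
  Paffenholz and Ziegler \cite{PZ} found infinitely many
  $(d-2)$-simplicial $2$-simple $d$-polytopes for each $d\ge3$. We
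  determine which other complementary degrees of simpliciality and
  simplicity occur in high dimensions: For all sufficiently large $d$,
  a $k$-simplicial $(d-k)$-simple $d$-polytope other than the simplex
  exists if and only if $\min\{k,d-k\}\le3$.

  We also construct infinitely many $5$-simplicial $3$-simple
  $8$-polytopes. Up to duality, this is the one case with $d\le8$ left
  open by Novik and Zheng \cite{NZ}.
\end{abstract}


\section*{Introduction}

A $d$-polytope is \emph{$k$-simplicial} if its $k$-faces are
simplices, and \emph{$h$-simple} if its dual is $h$-simplicial. Only
the simplex has both properties with $k+h>d$ \cite[p.~65]{Gr}. Thus the
extremal case is $k+h=d$, which for $k=1$ and $k=d-1$ consists of the
simple and of the simplicial polytopes. The question of what lies in
between goes back to Gr\"unbaum \cite[Ex.~9.7.7]{Gr}; see also Kalai
\cite[Problem~19.5.23]{Kal}.

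The $E_t$-construction of Paffenholz and Ziegler \cite{PZ} yields
infinite families for $h=2$ in all dimensions. Novik and Zheng
\cite{NZ} showed that there are exponentially many such polytopes.
They also obtained infinite families for all pairs $(k,h)$ with
$k+h\le8$ except for $(3,5)$ and $(5,3)$, and they asked whether there
are infinite families for all pairs \cite[Question~1.1(2)]{NZ}. The
half-cubes provide one example with $k=3$ in each dimension. As far as
we know, no pair $(k,h)$ has been excluded so far.

Here we prove the following two results.
\begin{compactenum}
\item For all but finitely many pairs $(k,h)$ with $k,h\ge4$, the
  simplex is the only $k$-simplicial $h$-simple polytope of dimension
  $k+h$ (Theorem~\ref{thm:main}).
\item There are infinite families for $(k,h)=(3,5)$ and $(5,3)$
  (Theorem~\ref{thm:35}).
\end{compactenum}
The first result settles the existence problem for every $k$ once $d$
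is large, and it answers the question of Novik and Zheng in the
negative. The half-cubes show that the bound $4$ is optimal. The second
result completes the extension of the Paffenholz--Ziegler theorem to all
pairs with $k+h\le8$. The threshold in the first result is effective,
but enormous; in particular, we do not decide the case $k=h=5$.

We first describe the boolean intervals in the face lattices in
question (Section~\ref{sec:lattices}). Then we attach $h$-polynomials
to these lattices, and split off the contribution of the long boolean
intervals (Section~\ref{sec:h}). For $k=4$, a Dehn--Sommerville
relation forces the remainder to be large, while a count of facets
shows that it is small (Section~\ref{sec:polytopes}).

The use of $h$-vectors to constrain the faces of high-dimensional
polytopes is due to Nikulin \cite{Nik} for simple polytopes, and to
Khovanskii \cite{Kho} for polytopes that are simple at the edges; see
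also Timorin \cite{Tim} and Kalai \cite{Kal90}. For simple polytopes,
the partitions of Lemma~\ref{lem:blocks} appear in the work of
De~Loera, Fang, Guo, Lu and Zheng \cite[Sect.~2]{DFGLZ}. Our
construction in dimension $8$ adapts the idea of gluing symmetric
polytopes end-to-end, from Eppstein, Kuperberg and Ziegler \cite{EKZ}
and from~\cite{PZ}.


\section{Face lattices}\label{sec:lattices}

See \cite{Gr} and \cite{Zie} for the basic facts about polytopes. The
faces of a polytope $P$ include $\emptyset$ and $P$. For faces
$T\subseteq G$ we write $G/T$ for a polytope whose face lattice is the
interval $[T,G]$. A face $G$ of a $d$-polytope $P$ is \emph{simple} if
$[G,P]$ is boolean, that is, if $G$ lies in exactly $d-\dim G$ facets.
So $P$ is $h$-simple if and only if its $(d-h-1)$-faces are simple. We
identify faces that are simplices with their vertex sets.

\begin{definition}
  Let $k,h\ge1$. A polytope has \emph{type $(k,h)$} if it is
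  $k$-simplicial, $h$-simple, and of dimension exactly $k+h$.
\end{definition}

If $P$ has type $(k,h)$, then its dual has type $(h,k)$, its
$(k+j)$-faces have type $(k,j)$ for $j\ge1$, and its vertex figures
have type $(k-1,h)$ for $k\ge2$.

For a polytope of type $(k,h)$ we always put
\[
m\ :=\ h+1,
\]
and we reserve the letter $\sigma$ for the $(k-1)$-faces. Each of them
is a simplex and is simple. Let $A(\sigma)$ be the set of the $m$
faces of dimension $k$ that contain $\sigma$. The faces that contain
$\sigma$ correspond to the subsets $I\subseteq A(\sigma)$. We denote
them by $\sigma_I$, so $\dim\sigma_I=k-1+|I|$.

\begin{lemma}\label{lem:adjacent}
  A $2$-simplicial polytope with two adjacent simple vertices is a
  simplex. So is a $2$-simple polytope with two adjacent simplex facets.
\end{lemma}

\begin{proof}
  Let $n$ be the dimension. The edge between two simple vertices $u,v$
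  lies in $n-1$ triangles, whose third vertices are all the other
  neighbors of $u$ and of $v$. By Balinski's theorem \cite{Bal} the
  graph of an $n$-polytope is $n$-connected, so there are no further
  vertices. The second claim is dual to the first.
\end{proof}

\begin{lemma}\label{lem:blocks}
  Let $P$ have type $(k,h)$, and let $T\subsetneq\sigma$.
  \begin{compactitem}
  \item[\rm(1)] There is a partition $\Pi(T,\sigma)$ of $A(\sigma)$
    such that $\sigma_I/T$ is a simplex if and only if $I$ is contained
    in a block.
  \item[\rm(2)] $\Pi(T,\sigma)$ is the common refinement of the
    partitions $\Pi(\sigma\setminus w,\sigma)$ for $w\in\sigma\setminus T$.
  \end{compactitem}
\end{lemma}

\begin{proof}
  (1): Call $I$ \emph{flat} if $\sigma_I/T$ is a simplex. One-element
  sets are flat, and so are subsets of flat sets. If $|I|\ge3$, then
  $\sigma_I/T$ is $2$-simple. Hence by Lemma~\ref{lem:adjacent} such a
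  set $I$ is flat as soon as two of its subsets of size $|I|-1$ are
  flat. The case $|I|=3$ shows that the flat pairs define an equivalence
  relation. By induction on $|I|$, all subsets of an equivalence class
  are flat.

  (2): Let $w,w'\in\sigma\setminus T$ be distinct, and $I\neq\emptyset$.
  Then $\sigma_I/T$ is $2$-simplicial, and $T\cup w$ and $T\cup w'$
  represent adjacent vertices of it. So it is a simplex if and only if
  both $\sigma_I/(T\cup w)$ and $\sigma_I/(T\cup w')$ are simplices. Now
  use induction on $|\sigma\setminus T|$.
\end{proof}

\begin{definition}
  A block $B$ of $\Pi(T,\sigma)$ is \emph{big} if $|B|>m/2$. In this
  case we put $s(T,\sigma):=|B|$, and we call the face $\sigma_B$
  \emph{$T$-large}. The \emph{defect} of the pair $(T,\sigma)$ is
  \[
  x(T,\sigma)\ :=\
  \begin{cases}
    1-s(T,\sigma)/m & \text{if $\Pi(T,\sigma)$ has a big block,}\\
    1/2 & \text{otherwise.}
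  \end{cases}
  \]
\end{definition}

The $T$-large faces are those faces $M\supseteq T$ of dimension
greater than $k-1+m/2$ that are maximal subject to $M/T$ being a
simplex. This description does not refer to $\sigma$. Thus such a face
$M$ comes from the big block of $\Pi(T,\sigma)$ for \emph{every}
$\sigma$ with $T\subset\sigma\subset M$. In particular, a face
$G\supseteq T$ of dimension at least $k-1$ lies in at most one
$T$-large face.


\section{$h$-Polynomials}\label{sec:h}

In this section $P$ is a polytope of type $(k,h)$, and $N:=f_{k-1}(P)$.
For a face $G$ we put $j(G):=\dim G-k+1$. For a polynomial
$p=\sum_{l=0}^m p_lt^l$ we define the reverse polynomial and the
\emph{tail sums} by
\[
p^*(t):=t^mp(1/t),\qquad p\tail{i}:=\sum_{l\ge i}p_l .
\]

\begin{definition}
  For a face $T$ of dimension at most $k-2$, and for $0\le i\le k-1$, let
  \[
  H_T(t)\ :=\sum_{G\supseteq T,\ j(G)\ge0}(t-1)^{j(G)},
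  \qquad
  W_i\ :=\sum_{\dim T=i-1}H_T .
  \]
  We write $H_T=L_T+R_T$, where $L_T$ collects the terms for which $G$
  lies in a $T$-large face.
\end{definition}

Note that $W_i(1)=\binom ki N$. If $\dim T=k-2$, then $H_T$ is the
usual $h$-polynomial of the simple $m$-polytope $P/T$. By the
Dehn--Sommerville equations and Stanley's theorem \cite{Sta}, the
$h$-vector of a simple polytope is symmetric and unimodal. Hence
\emph{the coefficients of $W_{k-1}$ are symmetric and unimodal}.

\begin{proposition}\label{prop:DS}
  For $k=3$ and for $k=4$, respectively, we have
  \begin{align}
    W_1+W_1^*\ &=\ 2W_2,\label{eq:DS3}\\
    (W_1-2W_0)+(W_1-2W_0)^*\ &=\ W_3.\label{eq:DS4}
  \end{align}
\end{proposition}

\begin{proof}
  A face $G$ with $j(G)\ge0$ is simple, so
  $t^{m-j(G)}=\sum_{Y\supseteq G}(t-1)^{j(Y)-j(G)}$. Therefore
  \[
  H_T^*\ =\sum_{Y\supseteq T,\ j(Y)\ge0}(t-1)^{j(Y)}
  \sum_{T\subseteq G\subseteq Y,\ j(G)\ge0}(-1)^{j(G)}
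  \ =\sum_{G\supseteq T,\ j(G)<0}(-1)^{j(G)+1}H_G,
  \]
  where the last step is Euler's relation for the intervals $[T,Y]$.
  Summation over $T$ gives
  $W_i^*=\sum_{l=i}^{k-1}(-1)^{k-1-l}\binom li W_l$. For $k=3$ and
  $i=1$ this is \eqref{eq:DS3}. For $k=4$ we get $W_1^*=W_1-2W_2+3W_3$
  and $W_0^*=-W_0+W_1-W_2+W_3$, and hence \eqref{eq:DS4}.
\end{proof}

The next lemma is a dual form of the known fact that simplicial
skeleta of polytopes are partitionable. It follows by iterating the
standard method of sorting faces by their lowest vertex.

\begin{lemma}\label{lem:partition}
  Let $Q$ be a polytope whose $r$-faces are simple, $r\ge0$, and let
  $\ell$ be an affine function that vanishes at no vertex. Then the
  faces of dimension at least $r$ on which $\ell$ is positive can be
  partitioned into intervals whose minimal elements have dimension~$r$.
\end{lemma}

\begin{proof}
  Perturb $\ell$ so that it takes distinct values on the vertices, and
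  group the faces according to their lowest vertex $v$, where
  $\ell(v)>0$. If $r=0$, then the group of $v$ is the interval between
  $v$ and the face spanned by the increasing edges at $v$. If $r>0$,
  realize $Q/v$ as a hyperplane section of $Q$. Then the group of $v$
  corresponds to the faces of $Q/v$ of dimension at least $r-1$ on
  which $\ell-\ell(v)$ is positive, and we are done by induction.
\end{proof}

For $a\ge1$ and $s\ge0$ define
\[
\beta_{a,s}(t)\ :=\ \binom{a+s}{a}^{-1}\sum_{l=0}^s\binom{a-1+s-l}{a-1}t^l .
\]

\begin{proposition}\label{prop:tails}
  Let $T$ be a face with $k-a$ vertices, $1\le a\le k$.
  \begin{compactitem}
  \item[\rm(1)] The coefficients of $H_T$ and the tail sums of $R_T$
    are nonnegative.
  \item[\rm(2)] $L_T=\sum_\sigma\beta_{a,s(T,\sigma)}$, where the sum is
    over all $\sigma\supset T$ for which $\Pi(T,\sigma)$ has a big block.
  \end{compactitem}
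\end{proposition}

\begin{proof}
  (1): Apply Lemma~\ref{lem:partition} to $P/T$, with $r=a-1$ and
  $\ell=1$. This partitions the faces counted by $H_T$ into intervals
  $[\sigma,\sigma_{U(\sigma)}]$, one for each $\sigma\supset T$. Such an
  interval contributes $t^{|U(\sigma)|}$ to $H_T$. Its contribution to
  $L_T$ is $t^{|U(\sigma)\cap B|}$ if $\Pi(T,\sigma)$ has a big block
  $B$, and $0$ otherwise. In both cases the difference has nonnegative
  tail sums.

  (2): Let $M$ be $T$-large with $j(M)=s$. The interval $[T,M]$ is
  boolean of length $a+s$, so it contains $\binom{a+s}{a}$ faces
  $\sigma$. It contributes $\sum_{j\ge0}\binom{a+s}{a+j}(t-1)^j$ to
  $L_T$. If we sort the subsets of $\{1,\dots,a+s\}$ of size at least
  $a$ by their $a$-th smallest element, we see that this equals
  $\binom{a+s}{a}\beta_{a,s}$.
\end{proof}


\section{Polytopes}\label{sec:polytopes}

The vertex figures of the faces of a polytope of type $(4,h)$ lead us
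to polytopes with $k=3$, so we treat these first. Then we prove the
non-existence theorem. The construction in dimension~$8$, which is
independent of the rest, comes after that.


\subsection{Counting facets}

For $n\ge5$, the $n$-dimensional half-cube has exactly $2n$ facets that
are not simplices. We show that in high dimensions this is within one
of the minimum.

\begin{theorem}\label{thm:facets}
  There is an $n_0\ge5$ such that for $n\ge n_0$, every polytope of
  type $(3,n-3)$ other than the simplex has at least $2n-1$ facets that
  are not simplices.
\end{theorem}

If there is a simplex facet, we find the required facets next to it.
Otherwise it suffices to count all facets. For this we locate a face of
linear dimension that has a simplex facet or a simple vertex, and show
that this face alone has superlinearly many facets.

\begin{lemma}\label{lem:simplexfacet}
  Let $Q$ have type $(3,n-3)$, $n\ge5$. Assume that $Q$ has a simplex
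  facet, but is not a simplex. Then
  \begin{compactitem}
  \item[\rm(1)] $Q$ has at least $\binom{n-1}2$ facets, and
  \item[\rm(2)] $Q$ has at least $2n-1$ facets that are not simplices.
  \end{compactitem}
\end{lemma}

\begin{proof}
  Let $S=\{e_1,\dots,e_n\}$ be a simplex facet, and let $F_i$ be the
  facet adjacent to it along $S\setminus e_i$. By
  Lemma~\ref{lem:adjacent} no $F_i$ is a simplex. We call the facets
  other than $S,F_1,\dots,F_n$ \emph{extra}. All triangles of $Q$ are
  simple. Hence an extra facet contains at most two vertices of $S$,
  and for $|I|\ge3$ the face $Y_I:=\bigcap_{p\notin I}F_p$ has dimension
  $|I|$. In particular, $Y_{ijl}$ is a tetrahedron. Its vertices are
  $e_i,e_j,e_l$ and one vertex $z_{ijl}\notin S$.

  (1): By Lemma~\ref{lem:adjacent}, at least $n-1$ of the vertices $e_i$
  are not simple. For each of these, the same lemma applied to $Q/e_i$
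  shows that at most one edge $e_ie_j$ is simple. So at least
  $(n-1)(n-2)/2$ edges of $S$ are not simple. Each of them lies in an
  extra facet, and these facets are distinct.

  (2): Let every extra facet that meets $S$ and is not a simplex
  distribute a weight of $1$ equally among its vertices in $S$. It
  suffices to show that each non-simple vertex $e_i$ receives at
  least~$1$. If this fails, then $e_i$ lies in at most one extra facet
  $G$ that is not a simplex, and if $G$ exists, then it contains a
  second vertex $e_c$ of $S$.

  Call $j\neq i$ \emph{good} if the edge $e_ie_j$ is not simple and is
  not contained in $G$. There are at least $n-3\ge2$ good indices. For
  good $j$ choose an extra facet $K_j\supset e_ie_j$. It is a simplex,
  so the $n$ facets adjacent to it are not. Exactly $n-2$ of them
  contain $e_ie_j$, and these can only be the facets $F_l$ with
  $l\neq i,j$. Thus the vertices of $K_j$ are $e_i$, $e_j$, and the
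  $n-2$ vertices $z_{ijl}$, which therefore are distinct.

  The facet adjacent to $K_j$ along $K_j\setminus e_j$ contains $e_i$
  but not $e_j$, so it is $F_j$ or $G$. If it were $F_j$, then for
  distinct $l,l'\neq i,j$ the tetrahedron $Y_{ill'}$ would contain both
  $z_{ijl}$ and $z_{ijl'}$, which is impossible. So $G$ exists, and it
  contains $z_{ijl}$ for all good $j$ and all $l\ne i,j$.

  Now take two good indices $j,j'$ and consider the $4$-face
  $Y:=Y_{ijj'c}$. The face $G\cap Y$ misses $e_j$, so it has at most
  four vertices. It contains the four distinct vertices
  $e_i,e_c,z_{ijc},z_{ijj'}$, and also $z_{ij'c}\neq z_{ijj'}$. Hence
  $z_{ij'c}=z_{ijc}$. But then the triangle $e_ie_cz_{ijc}$ lies in three
  facets of $Y$, namely $Y_{ijc}$, $Y_{ij'c}$ and $G\cap Y$. This is a
  contradiction.
\end{proof}

\begin{lemma}\label{lem:simplevertex}
  Let $Q$ have type $(3,n-3)$. If $Q$ has a simple vertex, but is not a
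  simplex, then it has at least $\frac13n^{6/5}$ facets.
\end{lemma}

\begin{proof}
  Any three of the $n$ neighbors of the simple vertex $u$ form a
  tetrahedron with $u$. So they form a triangle, which lies in $n-2$
  facets, and exactly one of these facets misses $u$. Let $s\ge3$ be the
  largest number of neighbors on a facet that misses $u$. We have $s<n$,
  as $Q$ is not a simplex.

  By counting triples we get at least $\binom n3/\binom s3\ge(n/s)^3$
  facets. On the other hand, take a facet that misses $u$ and contains
  $s$ neighbors, and a neighbor $y$ outside it. The triples made of $y$
  and two of these $s$ neighbors determine $\binom s2\ge s^2/3$ distinct
  facets. Use the first bound for $s\le n^{3/5}$, and the second one
  otherwise.
\end{proof}

\begin{lemma}\label{lem:longface}
  For $n\ge72$, every polytope of type $(3,n-3)$ has a face $Y$ of
  dimension at least $n/15$ with a vertex that is simple in $Y$.
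\end{lemma}

\begin{proof}
  Here $m=n-2\ge70$, and the faces $\sigma$ are the $N$ triangles. By
  Proposition~\ref{prop:tails}(1), $W_1/(3N)$ and $W_2/(3N)$ are the
  generating functions of random variables $\xi'$ and $\xi$. We have
  $W_1'(1)=4f_3=mN$, so $\E\,\xi'=m/3$. Thus \eqref{eq:DS3} yields
  \[
  \E\,|\xi-\tfrac m2|\ =\ \E\,|\xi'-\tfrac m2|\ \ge\ \tfrac m6 .
  \]
  The distribution of $\xi$ is symmetric and unimodal, so it is a
  mixture of uniform distributions on sets of $\lambda$ consecutive
  integers centered at $m/2$. Each of these has mean absolute deviation
  at most $\lambda/4$ and variance $(\lambda^2-1)/12$. Hence
  $\E\,\lambda\ge2m/3$, and
  \[
  \Var\xi\ \ge\ \tfrac1{27}m^2-\tfrac1{12}.
  \]

  Consider the triples $(T,\sigma,I)$, where $T$ is an edge of $\sigma$
  and $I\subseteq A(\sigma)$ is a pair. Let $p$ be the proportion of
  those for which the polygon $\sigma_I/T$ is a triangle. The number
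  $3N\,\E\binom\xi2$ counts the pairs $(T,\sigma_I)$, and each such pair
  comes from as many triples as the polygon has vertices. So
  $\E\binom\xi2\le\binom m2\big(\frac p3+\frac{1-p}4\big)$. With
  $\E\,\xi=m/2$ this gives $\Var\xi\le\frac m4+\frac{p}{12}m^2$, and
  therefore
  \[
  p\ \ge\ \tfrac49-\tfrac3m-\tfrac1{m^2}\ \ge\ \tfrac25 .
  \]

  Thus for some $\sigma$, the three sets of flat pairs that belong to
  the edges of $\sigma$ have densities with sum at least $6/5$. By
  inclusion-exclusion, two of these sets intersect with density at least
  $1/15$. Let $v$ be the common vertex of the two edges. By
  Lemma~\ref{lem:blocks}(2) the intersection consists of the pairs
  inside the blocks of $\Pi(v,\sigma)$. So this partition has a block
  $B$ with $|B|-1\ge(m-1)/15$, and we take $Y:=\sigma_B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:facets}]
  By Lemma~\ref{lem:simplexfacet}(2) we may assume that no facet is a
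  simplex. Let $Y$ be as in Lemma~\ref{lem:longface}. If $Y$ is not a
  simplex, we apply Lemma~\ref{lem:simplevertex} to it. Otherwise we
  extend $Y$ to a maximal simplex face, and apply
  Lemma~\ref{lem:simplexfacet}(1) to a face that has this simplex as a
  facet. In both cases we find a face with $\Omega(n^{6/5})$ facets. A
  polytope has at least as many facets as any of its faces, so the claim
  follows for large $n$.
\end{proof}


\subsection{Non-existence in high dimensions}

\begin{theorem}\label{thm:main}
  There is an $h_0$ such that every polytope of type $(k,h)$ with
  $\min\{k,h\}\ge4$ and $\max\{k,h\}\ge h_0$ is a simplex.
\end{theorem}

By duality we may assume that $h\ge k$. If a $2$-simplicial polytope is
not a simplex, then by Lemma~\ref{lem:adjacent} one of its vertex
figures is not a simplex either. So we may also assume that $k=4$.

For the rest of this subsection, $P$ is a polytope of type $(4,h)$ that
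is not a simplex. The faces $\sigma$ are its $N$ tetrahedra. We put
\[
x_\sigma:=x(\emptyset,\sigma),\qquad X:=\sum_\sigma x_\sigma .
\]
Every $\Pi(\emptyset,\sigma)$ has at least two blocks, so $X>0$.
However, $X/N$ might be as small as $1/m$, and thus all error terms
have to be proportional to the defects. All implied constants below are
absolute. For $a\in\{3,4\}$ and $0\le x\le\frac12$ let
\[
\varphi_a(x)\ :=\ \frac{a\,(1-2x)^{a-1}}{2^{a-1}(1-x)^a}.
\]
These functions describe the middle coefficients of the polynomials
$\beta_{a,s}$.

\begin{lemma}\label{lem:middle}
  Let $a\in\{3,4\}$, $m/2<s\le m$ and $0\le l\le m$. Put $x=1-\frac sm$
  and $\delta=|\frac lm-\frac12|+\frac1m$, and let $c_a(s,l)$ be $m+1$
  times the coefficient of $t^l$ in $\beta_{a,s}$. Then
  \[
  c_a(s,l)-c_a(m,l)\ =\ \varphi_a(x)-\varphi_a(0)+O(x\delta).
  \]
  This remains true if $c_a(s,l)$ is replaced by $0$ and $x$ by $\frac12$.
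\end{lemma}

\begin{proof}
  We have $c_a(s,l)=\Phi(q,y,\eps)$ for
  $(q,y,\eps)=(\frac sm,\frac lm,\frac1m)$, where
  \[
  \Phi(q,y,\eps)\ :=\ \frac{a(1+\eps)}{q+a\eps}\,
  \prod_{r=1}^{a-1}\max\Big\{0,\,1-\frac{y}{q+r\eps}\Big\},
  \]
  and $\varphi_a(x)=\Phi(1-x,\frac12,0)$. So the error term is
  \[
  \Phi(q,y,\eps)-\Phi(1,y,\eps)-\Phi(q,\tfrac12,0)+\Phi(1,\tfrac12,0).
  \]
  As $\Phi$ is Lipschitz on $[\frac12,1]\times[0,1]^2$, this is
  $O(\min\{x,\delta\})$, which suffices if $x\ge\frac18$ or
  $\delta\ge\frac18$. Otherwise all arguments lie in the box
  $[\frac78,1]\times[\frac38,\frac58]\times[0,\frac18]$. There $\Phi$ is
  smooth, so the double difference is $O(x\delta)$. The last claim holds
  since $\varphi_a(\frac12)=0$ and $c_a(m,l)=\varphi_a(0)+O(\delta)$.
\end{proof}

\begin{lemma}\label{lem:local}
  For every tetrahedron $\sigma$ we have $x(v,\sigma)\le x_\sigma$ for
  all $v\in\sigma$, and
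  \[
  \frac12\sum_{v\in\sigma}\big(\varphi_3(x(v,\sigma))-\varphi_3(0)\big)
  \ -\ \big(\varphi_4(x_\sigma)-\varphi_4(0)\big)\ \le\ -\frac{x_\sigma}8 .
  \]
\end{lemma}

\begin{proof}
  Write $x_v=x(v,\sigma)$. The first claim holds since
  $\Pi(\emptyset,\sigma)$ refines $\Pi(v,\sigma)$.

  Next we show that $\sum_vx_v\ge3x_\sigma$, using
  Lemma~\ref{lem:blocks}(2). If some $\Pi(\sigma\setminus w,\sigma)$ has
  no big block, then $x_v=\frac12$ for the three vertices $v\neq w$, and
  we are done. Otherwise let $C_w$ be the complement of the big block of
  $\Pi(\sigma\setminus w,\sigma)$, and put
  $\gamma=\frac1m|\bigcup_wC_w|>0$ and
  $\gamma_v=\frac1m|\bigcup_{w\neq v}C_w|$. Then
  $x_\sigma=\min\{\frac12,\gamma\}$ and
  $x_v=\min\{\frac12,\gamma_v\}\ge x_\sigma\gamma_v/\gamma$. Each element
  of $\bigcup_wC_w$ lies in at least three of the four smaller unions, so
  $\sum_v\gamma_v\ge3\gamma$, as required. It follows that also
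  $\sum_vx_v^2\ge\frac94x_\sigma^2$.

  For $0\le x\le\frac12$ we have
  \begin{align*}
    (1+x)(1-x)^3-(1-2x)\ &=\ x^3(2-x)\ \ge\ 0,\\
    (1-2x)^3-(1-2x-2x^2)(1-x)^4\ &=\ x^4(3-6x+2x^2)\ \ge\ 0,
  \end{align*}
  and hence $\varphi_3(x)-\varphi_3(0)\le-\frac34x-\frac32x^2$ and
  $\varphi_4(x)-\varphi_4(0)\ge-x-x^2$. So the expression in the lemma is
  at most
  $-\frac98x_\sigma-\frac{27}{16}x_\sigma^2+x_\sigma+x_\sigma^2
  \le-\frac18x_\sigma$.
\end{proof}

Let $R:=\sum_vR_v$, where $v$ runs through the vertices of $P$, and let
$r_j$ be the coefficient of $(t-1)^j$ in $R+R_\emptyset$. So $r_j$
counts the pairs $(T,G)$, where $T$ is empty or a vertex, and
$G\supseteq T$ is a $(3+j)$-face that lies in no $T$-large face.

\begin{lemma}\label{lem:remainder}
  There is an absolute constant $C_1$ such that
  \[
  r_j\ \le\ C_1\,2^{-j}j^{-3/2}\binom mj X\qquad\text{for } n_0\le j\le m .
  \]
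\end{lemma}

\begin{proof}
  First consider the pairs for which $G/T$ is a simplex. There are at
  least $\binom{j+3}3$ tetrahedra $\sigma$ between $T$ and $G$. For each
  of them $G=\sigma_I$, where $I$ lies in a block of $\Pi(T,\sigma)$
  that is not big. These blocks have total size at most $2x_\sigma m$,
  and each of them satisfies
  $\binom{|B|}j\le2^{1-j}\frac{|B|}m\binom mj$. There are five choices
  of $T$ for each $\sigma$, so the number of such pairs is at most
  $20\cdot2^{-j}\binom mjX/\binom{j+3}3$.

  Now let $u_j$ be the number of pairs $(v,G)$ with $\dim G=3+j$ for
  which $G/v$ is not a simplex. Every $(3+j)$-face that is not a simplex
  occurs in such a pair, so at most $2u_j$ pairs remain to be counted.

  For given $(v,\sigma)$ and $j\ge2$, the proportion of $j$-sets
  $I\subseteq A(\sigma)$ that lie in no block of $\Pi(v,\sigma)$ is at
  most $j\,x(v,\sigma)$. Hence $u_{n_0}\le4n_0\binom m{n_0}X$. For
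  $j>n_0$ we apply Theorem~\ref{thm:facets} to the polytopes $G/v$,
  which have type $(3,j-1)$ and dimension $j+2$. As each $(2+j)$-face
  lies in $m-j+1$ faces of dimension $3+j$, we get
  $(2j+3)u_j\le(m-j+1)u_{j-1}$. Therefore
  \[
  u_j\Big/\binom mj\ \le\ 4n_0X\prod_{i=n_0+1}^j\frac{i}{2i+3}
  \ =\ O\big(2^{-j}j^{-3/2}X\big).\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  For $1\le i\le m/2$ we put
  \[
  p[i]\ :=\ \sum_{l=i}^{m-i}p_l\ =\ p\tail i-p\tail{m+1-i},
  \qquad z_i\ :=\ \frac{m+1-2i}{m+1}.
  \]
  Note that $p^*[i]=p[i]$. The coefficients of $W_3$ are symmetric and
  unimodal with sum $4N$, so \eqref{eq:DS4} yields
  \begin{equation}\label{eq:lower}
    \big(\tfrac12W_1-W_0\big)[i]\ =\ \tfrac14W_3[i]\ \ge\ Nz_i .
  \end{equation}
  For the simplex of the same dimension this holds with equality. By
  Proposition~\ref{prop:tails}(2), this means that
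  $2\beta_{3,m}[i]-\beta_{4,m}[i]=z_i$.

  Let $L:=\sum_vL_v$. By Proposition~\ref{prop:tails}(2), the
  contribution of a tetrahedron $\sigma$ to $\frac12L-L_\emptyset$ is
  \[
  \tfrac12\sum_{v\in\sigma}\beta_{3,s(v,\sigma)}-\beta_{4,s(\emptyset,\sigma)},
  \]
  where terms without a big block are omitted. We compare this with
  $2\beta_{3,m}-\beta_{4,m}$, using Lemmas \ref{lem:middle}
  and~\ref{lem:local}. There are $(m+1)z_i$ indices $l$ with
  $i\le l\le m-i$, and they satisfy $\delta\le3z_i$. So with an absolute
  constant $C_2$ we obtain
  \begin{equation}\label{eq:upper}
    \big(\tfrac12L-L_\emptyset\big)[i]\ \le\
    Nz_i-X\big(\tfrac18z_i-C_2z_i^2\big).
  \end{equation}
  Subtract \eqref{eq:upper} from \eqref{eq:lower}. Since the tail sums of
  $R$ and of $R_\emptyset$ are nonnegative, we get
  \begin{equation}\label{eq:gap}
    X\big(\tfrac18z_i-C_2z_i^2\big)\ \le\ \tfrac12R[i]-R_\emptyset[i]
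    \ \le\ R\tail i+R_\emptyset\tail{m+1-i}.
  \end{equation}

  For $j\ge1$, the coefficient of $(t-1)^j$ in a polynomial $p$ is
  $\sum_l\binom ljp_l=\sum_{i=1}^m\binom{i-1}{j-1}p\tail i$. We multiply
  \eqref{eq:gap} by $\binom{i-1}{j-1}$ and sum over $1\le i\le m/2$. In
  this range $\binom{i-1}{j-1}\le\binom{m-i}{j-1}$, so the right-hand
  sides add up to at most $r_j$. Now we apply
  Lemma~\ref{lem:remainder} and divide by $\binom mjX$:
  \begin{equation}\label{eq:final}
    \binom mj^{-1}\sum_{1\le i\le m/2}\binom{i-1}{j-1}
    \big(\tfrac18z_i-C_2z_i^2\big)\ \le\ C_1\,2^{-j}j^{-3/2}
    \qquad\text{for }n_0\le j\le m.
  \end{equation}
  This inequality involves only $j$ and $m$. For fixed $j$ and
  $m\to\infty$, its left-hand side tends to
  \[
  j\int_0^{1/2}y^{j-1}\Big(\frac{1-2y}8-C_2(1-2y)^2\Big)\,dy
  \ =\ 2^{-j}\Big(\frac1{8(j+1)}-\frac{2C_2}{(j+1)(j+2)}\Big).
  \]
  Fix $j\ge n_0$ so large that this exceeds $C_1\,2^{-j}j^{-3/2}$. Then
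  \eqref{eq:final} fails for all sufficiently large $m$, so $h=m-1$ is
  bounded.
\end{proof}

\begin{remark}
  The argument needs the full strength of Theorem~\ref{thm:facets}. With
  $2n-2$ in place of $2n-1$, the factor $j^{-3/2}$ would become $j^{-1}$,
  and we would not get a contradiction.
\end{remark}


\subsection{Realizations via reflections}

The merging operation of \cite{NZ} requires a simplex facet and a
simple vertex. For type $(3,5)$ we glue along half-cubes instead.

\begin{theorem}\label{thm:35}
  There are infinitely many combinatorially distinct polytopes of type
  $(3,5)$, and hence also of type $(5,3)$.
\end{theorem}

We represent a $d$-polytope $P$ by a pointed cone in $\R^{d+1}$, with
one inequality $g\ge0$ for each facet. Dimensions of faces still refer
to the polytope.

\begin{definition}
  Let $F$ be the facet of $P$ given by the linear form $f$. A
  \emph{pole} for $F$ is a vector $p$ such that $f(p)=-1$, all other
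  facet forms satisfy $g(p)\ge0$, and every $2$-face of $F$ lies in
  exactly one facet with $g(p)>0$.
\end{definition}

\begin{lemma}\label{lem:double}
  Let $P$ have type $(3,h)$, let $p$ be a pole for $F$, and let
  $\rho(y):=y+2f(y)p$. Then $P':=P\cup\rho P$ is a convex polytope of
  type $(3,h)$. Its facet forms are the forms $g$ and $g\circ\rho$ with
  $g\neq f$, where $g\circ\rho=g$ if and only if $g(p)=0$.
\end{lemma}

\begin{proof}
  Write $y=y'-\tau p$ with $\tau=f(y)$, so that $\rho$ changes the sign
  of $\tau$. The listed forms define the cone
  $\{y: g(y')\ge|\tau|\,g(p)\text{ for all }g\ne f\}$. This cone agrees
  with $P$ for $\tau\ge0$ and with $\rho P$ for $\tau\le0$. Some $g(p)$
  is positive, so a line through $0$ in this cone would lie in
  $\{\tau=0\}$, and hence in $P$. Thus the cone is pointed. Each listed
  form vanishes on a facet of $P$ or of $\rho P$, so it defines a facet.
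  As $(g\circ\rho)(p)=-g(p)$, there are no coincidences other than
  those stated.

  Let $G$ be a face of $P'$ of dimension $2$ or $3$. Suppose that all
  facet forms that vanish on $G$ also vanish at $p$. Then $G$ is
  $\rho$-invariant, and its span contains $p$. So $G\cap F$ is a face
  of $F$ of dimension at most $2$, which meets the relative interior of
  $G$. This face lies in a facet with $g(p)>0$, and hence so does $G$, a
  contradiction. Thus, up to the symmetry $\rho$, the face $G$ lies in a
  facet with $g(p)>0$. Then $\tau\ge0$ on $G$, so $G$ is a face of $P$.
  In particular, $P'$ is $3$-simplicial.

  If $G$ is a triangle that is not contained in $F$, then the same
  facet forms vanish on it in $P'$ as in $P$. If it is contained in $F$,
  then it loses $f$ and gains exactly one form $g\circ\rho$. So $P'$ is
  $h$-simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:35}]
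  Suppose that $P$ has type $(3,5)$, and that it has disjoint facets
  $F_1,F_2$ with poles $p_1,p_2$ such that $f_1(p_2)=f_2(p_1)=c\ge1$.
  Apply Lemma~\ref{lem:double} to $F_1$. The polytope $P'$ has more
  vertices than $P$, and it has the disjoint facets $F_2$ and
  $\rho F_2$. We have $(g\circ\rho)(p_2)=g(p_2)+2c\,g(p_1)\ge0$ for
  $g\neq f_1,f_2$, and $f_2(\rho p_2)=2c^2-1\ge1$. The facet forms that
  vanish on a triangle of $F_2$ have not changed. So $p_2$ is a pole for
  $F_2$ in $P'$, and by symmetry $\rho p_2$ is a pole for $\rho F_2$.
  Thus $P'$ satisfies the same assumptions as $P$, and we can iterate.

  We start with the Gosset--Elte polytope $1_{4,2}=\conv(W\omega_2)$,
  which has type $(3,5)$; see Section~\ref{subsec:known}. Here $W$ is
  the Weyl group of $E_8$, with simple reflections $s_i$ and fundamental
  weights $\omega_i$. The diagram is the path $1,3,4,5,6,7,8$, with the
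  node $2$ joined to $4$. By Wythoff's construction
  \cite[Sects.~11.6--11.8]{Cox}, the outer facet normals are
  $W\omega_1\cup W\omega_8$, and all triangles are equivalent under $W$
  to the one whose vertex set is the orbit of $\omega_2$ under $s_2$
  and $s_4$. Inner products of weights are integers, and
  \[
  \omega_1\cdot\omega_1=4,\quad
  \omega_8\cdot\omega_8=\omega_1\cdot\omega_8=2,\quad
  \omega_1\cdot\omega_2=5,\quad \omega_8\cdot\omega_2=3 .
  \]
  So in coordinates $(y_0,y)\in\R\times\R^8$ the facet forms are
  $5y_0-v\cdot y$ for $v\in W\omega_1$, and $3y_0-r\cdot y$ for
  $r\in W\omega_8$.

  Let $F_1$ be the facet with normal $\omega_1$, and let
  $p_1:=(1,\frac32\omega_1)$. Then $f_1(p_1)=-1$. By the Cauchy--Schwarz
  inequality, $v\cdot\omega_1\le3$ for $v\neq\omega_1$, and
  $r\cdot\omega_1\le2$. So at $p_1$ the other forms of the first kind
  are positive, and those of the second kind are nonnegative.

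  The reflections $s_1,s_6,s_7,s_8$ fix the above triangle pointwise. So
  the six facets that contain it have the normals $\omega_1$,
  $s_1\omega_1$, and the four vectors $r$ in the orbit of $\omega_8$
  under $s_6,s_7,s_8$. These four satisfy $r\cdot\omega_1=2$, so their
  forms vanish at $p_1$. Since $s_1$ exchanges the first two normals,
  every triangle of $F_1$ is equivalent to this one under the stabilizer
  of $\omega_1$. Hence $p_1$ is a pole for $F_1$. As $-1\in W$, the
  vector $p_2:=(1,-\frac32\omega_1)$ is a pole for the opposite facet
  $F_2$, and we get $c=11$.
\end{proof}


\subsection{Previously known examples}\label{subsec:known}

Polytopes of type $(1,d-1)$ are just the simple ones. The hypersimplices
have type $(2,d-2)$, and for $d\ge4$ the half-cube has type $(3,d-3)$
\cite[pp.~65,\,66]{Gr}. As observed by McMullen (see
\cite[Sect.~3.3]{PZ}), the Gosset--Elte polytope $r_{s,t}$ has type
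$(r+2,s+t-1)$. Among these polytopes, only $2_{4,1}$ has $k,h\ge4$.
Novik and Zheng \cite[Thm.~5.1]{NZ} constructed infinite families of all
types $(k,h)$ with $k,h\ge2$ and $k+h\le8$, other than $(3,5)$ and
$(5,3)$. Table~\ref{tab:overview} combines this with our results.

\begin{table}[htb]
\centering
\begin{tabular}{|c|c|l|l|}
\hline
$\min\{k,h\}$ & $d=k+h$ & non-simplices of type $(k,h)$ & source\\
\hline
$1$    & $d\ge2$       & infinitely many & simple polytopes\\
$2$    & $d\ge4$       & infinitely many & \cite{EKZ}, \cite{PZ}\\
$3$    & $d=6,7$       & infinitely many & \cite{NZ}\\
$3$    & $d=8$         & infinitely many & Theorem \ref{thm:35}\\
$3$    & $d\ge9$       & at least one    & half-cube\\
$4$    & $d=8$         & infinitely many & \cite{NZ}\\
$\ge4$ & $9\le d<2h_0$ & open in general & \\
$\ge4$ & $d\ge2h_0$    & none            & Theorem \ref{thm:main}\\
\hline
\end{tabular}
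\caption{Existence of polytopes of type $(k,h)$}\label{tab:overview}
\end{table}


\section{Some corollaries}

The first two statements follow at once from Theorems \ref{thm:main}
and~\ref{thm:35}, the examples just listed, and duality.

\begin{corollary}\label{cor:range}
  Let $d\ge2h_0$ and $1\le k\le d-1$. A $k$-simplicial $(d-k)$-simple
  $d$-polytope other than the simplex exists if and only if $k\le3$ or
  $k\ge d-3$.\qed
\end{corollary}

\begin{corollary}
  For $1\le k<d\le8$ there are infinitely many combinatorially distinct
  $k$-simplicial $(d-k)$-simple $d$-polytopes.\qed
\end{corollary}

Novik and Zheng \cite{NZ} found infinitely many self-dual
$k$-simplicial $2k$-polytopes for $k=2,3,4$. For large $k$, even the
symmetry of the $f$-vector is impossible.

\begin{corollary}
  Let $d\ge2h_0$ and $4\le k\le d-4$. Every $k$-simplicial $d$-polytope
  other than the simplex satisfies $(k+1)f_k>(d-k+1)f_{k-1}$. In
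  particular, for large $k$ the simplex is the only $k$-simplicial
  $2k$-polytope with a symmetric $f$-vector.
\end{corollary}

\begin{proof}
  We count incidences as in \cite[Lemma~3.1]{NZ}. Each $k$-face has
  $k+1$ facets. Each $(k-1)$-face lies in at least $d-k+1$ faces of
  dimension $k$, with equality only if it is simple. By
  Corollary~\ref{cor:range}, some $(k-1)$-face is not simple.
\end{proof}


\section{Open Problems}

\begin{compactenum}[1.]
\item Does Corollary~\ref{cor:range} hold for all $d\ge9$? By passing to
  faces, vertex figures and duals, one sees that this is true if and
  only if the simplex is the only polytope of type $(4,5)$.
\item For $d\ge9$, is there a polytope of type $(3,d-3)$ other than the
  simplex and the half-cube? Are there infinitely many?
\item Our proof uses the equation $k+h=d$ throughout. For large $k$, is
  there a $k$-simplicial $k$-simple polytope of any dimension, other
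  than a simplex?
\end{compactenum}


\begin{small}
\begin{thebibliography}{99}

\bibitem{Bal} M.~L. Balinski, On the graph structure of convex
  polyhedra in $n$-space, \emph{Pacific J. Math.} 11 (1961), 431--434.

\bibitem{Cox} H.~S.~M. Coxeter, \emph{Regular Polytopes}, third
  edition, Dover, 1973.

\bibitem{DFGLZ} J.~A. De~Loera, E.~X. Fang, S.~Guo, J.~Lu and H.~Zheng,
  On unavoidable faces of high-dimensional polytopes, arXiv:2609.00397.

\bibitem{EKZ} D.~Eppstein, G.~Kuperberg and G.~M. Ziegler, Fat
  $4$-polytopes and fatter $3$-spheres, arXiv:math/0204007.

\bibitem{Gr} B.~Gr\"unbaum, \emph{Convex Polytopes}, second edition,
  Springer, 2003.

\bibitem{Kal90} G.~Kalai, On low-dimensional faces that
  high-dimensional polytopes must have, \emph{Combinatorica} 10 (1990),
  271--280.

\bibitem{Kal} G.~Kalai, Polytope skeletons and paths, in:
  \emph{Handbook of Discrete and Computational Geometry}, third edition,
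  CRC Press, 2017, Chapter 19.

\bibitem{Kho} A.~G. Khovanskii, Hyperplane sections of polyhedra,
  toroidal manifolds, and discrete groups in Lobachevskii space,
  \emph{Funct. Anal. Appl.} 20 (1986), 41--50.

\bibitem{Nik} V.~V. Nikulin, On the classification of arithmetic groups
  generated by reflections in Lobachevsky spaces, \emph{Math. USSR Izv.}
  18 (1982), 99--123.

\bibitem{NZ} I.~Novik and H.~Zheng, The merging operation and
  $(d-i)$-simplicial $i$-simple $d$-polytopes, arXiv:2305.01829.

\bibitem{PZ} A.~Paffenholz and G.~M. Ziegler, The $E_t$-construction
  for lattices, spheres and polytopes, \emph{Discrete Comput. Geom.} 32
  (2004), 601--621; arXiv:math/0304492.

\bibitem{Sta} R.~P. Stanley, The number of faces of a simplicial convex
  polytope, \emph{Adv. Math.} 35 (1980), 236--238.

\bibitem{Tim} V.~Timorin, On polytopes simple in edges,
  arXiv:math/0010213.

\bibitem{Zie} G.~M. Ziegler, \emph{Lectures on Polytopes}, Springer,
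  1995.

\end{thebibliography}
\end{small}

\end{document}
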